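\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\dd}{\mathrm{d}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

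\begin{document}
\title{Local existence of Guderley--Mach configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The three-shock theory of Mach reflection has no solution for weak shocks. To resolve this von Neumann paradox, Guderley proposed in 1947 that the subsonic flow behind the reflected shock becomes sonic at the triple point and passes there into a centered expansion fan. We prove that such flows exist for the two-dimensional steady full Euler equations. Let the upstream Mach number be close to one, and let the incoming flow be any piecewise smooth supersonic flow with one incident shock. Near any point of that shock we construct an entropy solution with a transonic reflected shock, a sonic curve, a centered fan, a slip line and a Mach stem, all meeting at the given point. Behind the reflected shock, $1-M^2$ vanishes like $(\log|\xx|)^{-2}$, with a constant determined by the first zero of the Airy function. The key idea is to construct the stream function in the hodograph plane as a slowly modulated Airy solution of the Tricomi equation, which vanishes to infinite order along the Prandtl--Meyer curve.
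\end{abstract}
\maketitle

\section{Introduction}

In a Mach reflection the incident shock, the reflected shock and the Mach stem meet at a triple point, from which a slip line issues. Von Neumann \cite{vN} computed the states around this point by intersecting two shock polars; see also \cite{CF}. For strong shocks his theory agrees with experiment. For weak shocks the polars do not intersect \cite{Hen}, and yet a triple point is observed. This conflict is the \emph{von Neumann paradox}.

Guderley \cite{G1,G2} proposed a resolution with a fourth wave. In his picture the flow behind the reflected shock is subsonic, but becomes sonic at the triple point. A sonic curve leaves that point, and behind it a Prandtl--Meyer fan bridges the gap between the polars. The supersonic region is so small that it was found only fifty years later, in the computations of Vasil'ev and Kraiko \cite{VK}, Hunter and Brio \cite{HB}, Tesdall and Hunter \cite{TH}, and Tesdall, Sanders and Keyfitz \cite{TSK}, and in the experiments of Skews and Ashworth \cite{SA}. Computations also suggest that the flow has a singularity of logarithmic type at the triple point, where the reflected shock has infinite curvature \cite{VK,VEB}.

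The rigorous theory has so far stayed outside this regime. Regular reflection is treated, for potential flow, in the monograph of Chen and Feldman \cite{ChF}. The stability of three-shock configurations was studied by S.-X.~Chen \cite{C1,C2}, and recently J.~Chen, Deng and You \cite{CDY} proved that a direct Mach configuration persists locally under small perturbations of the incoming flow. These works start from a three-shock solution whose states are strictly subsonic or strictly supersonic. For weak shocks, Gamba, Rosales and Tabak \cite{GRT} excluded several kinds of singularities at the triple point in the transonic approximation, and Lai and Sheng \cite{LS} constructed centered waves on the supersonic side of a sonic boundary. To our knowledge, no solution joining a subsonic flow behind the reflected shock to a fan at the triple point has been constructed, even for potential flow or the transonic small disturbance equation. We construct such solutions for the full Euler system, with arbitrary incoming flow.

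Consider the steady Euler equations for a polytropic gas with $\gamma>1$:
\begin{equation}\label{euler}
\operatorname{div}(\rho\uu)=0,\qquad
\operatorname{div}(\rho\uu\otimes\uu)+\nabla p=0,\qquad
\operatorname{div}(\rho\BB\uu)=0 .
\end{equation}
Here $\uu=q(\cos\theta,\sin\theta)$, $c^2=\gamma p/\rho$, $M=q/c$, and
\[
\CA=\frac{p}{\rho^\gamma},\qquad \BB=\frac{q^2}2+\frac{c^2}{\gamma-1},\qquad \Sigma=(\CA,\BB).
\]
We regard $\rho,q,M$ as functions of $(p,\Sigma)$. The same applies, for $M\ge1$, to the Mach angle $\mu=\arcsin(1/M)$ and to
\[
a=\frac{\sqrt{M^2-1}}{\rho q^2}.
\]
On a shock, $\omega$ denotes the acute angle between the shock and the downstream velocity.

\begin{definition}
A {\bf flat Guderley configuration} is a solution of \eqref{euler} that is constant on rays from the origin $O$ and consists, in counterclockwise order, of
\[
U_0,\ S^I,\ U_1,\ S^R,\ U_2,\ \text{a fan},\ U_3,\ \Gamma,\ U_4,\ S^M .
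\]
The constant state $U_2$ is sonic, and $U_0,U_1,U_3,U_4$ are supersonic. The incident shock $S^I$ takes $U_0$ to $U_1$, the reflected shock $S^R$ takes $U_1$ to $U_2$, a Prandtl--Meyer expansion takes $U_2$ to $U_3$, and the Mach stem $S^M$ takes $U_0$ to $U_4$. Each of these four waves turns the flow counterclockwise. On the slip line $\Gamma$ we have $p_3=p_4$ and $\theta_3=\theta_4$.
\end{definition}

We rotate the axes so that $\theta_3=\theta_4=0$. Let $\theta_2'$ be the slope $\dd\theta/\dd p$ of the polar of $U_1$ at $U_2$, and $\theta_4'$ that of the polar of $U_0$ at $U_4$. Along the polar of $U_1$, at $U_2$, put $\kappa=-\dd(M^2)/\dd\theta$ and $\CA'=\dd\CA/\dd\theta$. Finally, set
\[
R=\frac{\theta_4'-a_4}{\theta_4'+a_4},\qquad
J=\frac{a_3-a_4}{a_3+a_4},\qquad
L=\frac{\tan\mu_4+\tan\omega_4}{\tan\mu_4-\tan\omega_4}>1 .
\]
Thus $R$ and $J$ are the reflection coefficients of the Mach stem and the slip line. We assume
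\begin{gather}
\theta_2'>0,\qquad \theta_4'>a_4,\qquad |\theta_2|<\omega_2,\tag{G1}\label{G1}\\
|\CA'|\int_{p_3}^{p_2}|\partial_\CA a(p,\Sigma_2)|\,\dd p<\tfrac14,\tag{G2}\label{G2}\\
100\,L\,|J|<R.\tag{G3}\label{G3}
\end{gather}
In particular $\kappa>0$ and $0<R<1$. Corollary \ref{cor} shows that these conditions hold throughout the weak shock regime.

An {\bf incoming flow} is a solution of \eqref{euler} near $O$ consisting of two supersonic flows $U^0$ and $U^1$, ahead of and behind a smooth shock through $O$, each smooth up to the shock. Let $z_0=-2.338\ldots$ be the largest zero of the Airy function.

\begin{theorem}\label{thm}
Let $(U^0,U^1)$ be an incoming flow whose values at $O$ are the states $U_0,U_1$ of a flat Guderley configuration satisfying \eqref{G1}--\eqref{G3}. Then \eqref{euler} has a bounded entropy solution $U$ in a neighbourhood of $O$ with the following properties.
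\begin{enumerate}
\item[(i)] $U$ equals the incoming flow ahead of two shocks $S^R$ and $S^M$ that meet at $O$. Behind them $U$ is continuous except on a slip line $\Gamma$ issuing from $O$, and $p,\theta$ are locally Lipschitz away from $O$.
\item[(ii)] A sonic curve issues from $O$. The flow is strictly subsonic between $S^R$ and this curve, and strictly supersonic between this curve and $S^M$.
\item[(iii)] The curves $S^R,\Gamma,S^M$ are $C^1$ up to $O$ and tangent there to their flat counterparts. As $\varrho\to0$, $U(\varrho\,\cdot)$ converges to the flat configuration, including its fan, locally uniformly off the four rays of discontinuity.
\item[(iv)] On the downstream side of $S^R$ we have $M<1$ and
\begin{equation}\label{law}
\lim_{\xx\to O}\,(\log|\xx|)^2\,(1-M^2)=\frac{4(\gamma+1)^2|z_0|^3}{\kappa^2}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
For every $\gamma>1$ there is $M_*>1$ with the following property. If $1<M_0<M_*$, every shock from $U_0$ to a supersonic state $U_1$ is, up to a reflection of the plane, the incident shock of a flat Guderley configuration satisfying \eqref{G1}--\eqref{G3}. Hence Theorem \ref{thm} applies to every incoming flow whose upstream Mach number at $O$ is less than $M_*$.
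\end{corollary}

The flat configuration has no subsonic point, so the theorem is new even for a piecewise constant incoming flow. By \eqref{law}, the flow behind $S^R$ is not H\"older continuous at $O$ with any exponent. It therefore lies outside the weighted H\"older spaces used for three-shock configurations in \cite{CDY}.

We do not linearize about the flat configuration, which is sonic in a whole sector. Instead we use the pressure and the flow angle as independent variables. In these variables the subsonic region is a thin wedge between the shock polar and the sonic line. After an anisotropic rescaling the wedge becomes a strip, and the stream function is close to the solution $e^t\operatorname{Ai}(z)$ of the Tricomi equation, with $t\approx\log|\xx|$. On the strip we solve a problem of mixed type by an energy method. In the fan we solve two transport equations. The two problems can be matched because the strip reflects waves with a bounded coefficient, while the fan reflects them only weakly. The slip line and the Mach stem are added last; there the sign of $R$ prevents the formation of a further shock.

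Several ingredients are classical. Pressure-based hodograph variables for rotational flow go back to Martin \cite{Mar} and Sedov \cite{Sed}. Airy solutions and the formal hodograph analysis of sonic points appear in \cite{G2}. The multiplier method is that of Friedrichs \cite{Fr}; see \cite{Kuz} for its use in accelerating transonic flow.

\begin{remark}[Scope of the result]
Theorem \ref{thm} is a local existence theorem for steady flow. No downstream condition is prescribed and no uniqueness is asserted. We do not continue the Mach stem to a wall, and we do not decide whether the supersonic region closes through the sequence of shocks computed in \cite{TH}.
\end{remark}

Section \ref{s2} introduces the hodograph equations, and Section \ref{s3} linearizes them about the Airy solution. Section \ref{s4} solves the linear problem of mixed type, and Section \ref{s5} treats the fan. Section \ref{s6} contains the fixed point argument and the proofs of the main results.

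\section{Reformulation in hodograph variables}\label{s2}

Put $s=p_2-p$ and $\zeta=x_1+ix_2$. Define the stream function by $\dd\psi=\rho q(\sin\theta\,\dd x_1-\cos\theta\,\dd x_2)$ and $\psi(O)=0$, so that $\psi>0$ on the streamlines crossing $S^R$. In a smooth flow $\Sigma=\Sigma(\psi)$. Subscripts on $q$, $a$ and $K:=q_{ss}$ denote partial derivatives of these quantities as functions of $(s,\psi)$, or of $(s,\tau)$ with $\tau=\log\psi$. Bernoulli's law gives
\[
q_s=\frac1{\rho q},\qquad K=\frac{M^2-1}{\rho^2q^3},\qquad K=qa^2\ \text{ if } M\ge1 .
\]

\begin{lemma}\label{hod}
Let $\psi(s,\theta)$ satisfy $\psi_\theta>0$, $q\psi_s^2-K\psi_\theta^2>0$ and
\begin{equation}\label{H}
q\psi_{ss}-K\psi_{\theta\theta}+2q_s\psi_s+q_\psi\psi_s^2-K_\psi\psi_\theta^2=0 .
\end{equation}
Then the form
\begin{equation}\label{dz}
\dd\zeta=-e^{i\theta}\big(K\psi_\theta\,\dd s+q\psi_s\,\dd\theta+iq_s\,\dd\psi\big)
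\end{equation}
is closed, $\zeta$ is a local diffeomorphism, and its inverse defines a solution of \eqref{euler}. A curve along which
\begin{equation}\label{slope}
q_s\,\dd\psi=\tan\omega\,(K\psi_\theta\,\dd s+q\psi_s\,\dd\theta)
\end{equation}
is mapped to a curve making the angle $\omega$ with the flow, and along it
\begin{equation}\label{pos}
\dd\zeta=-\frac{e^{i(\theta+\omega)}}{\rho q\sin\omega}\,\dd\psi .
\end{equation}
\end{lemma}

\begin{proof}
Take the exterior derivative of the right side of \eqref{dz} and divide by $-e^{i\theta}\dd s\wedge\dd\theta$. The real part is the left side of \eqref{H}, and the imaginary part is $(q_{ss}-K)\psi_\theta=0$. The Jacobian of $\zeta$ is $q_s(K\psi_\theta^2-q\psi_s^2)\neq0$. By \eqref{dz}, the mass flux through $\dd\zeta$ is $\dd\psi$. The fluxes of energy and momentum are then $\BB\,\dd\psi$ and $qe^{i\theta}\dd\psi+ip\,\dd\zeta$. The first is closed, and the exterior derivative of the second is
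\[
e^{i\theta}(q_s\psi_\theta-iq\psi_s)\,\dd s\wedge\dd\theta-i\,\dd s\wedge\dd\zeta=0 .
\]
Formula \eqref{pos} follows from \eqref{dz} and \eqref{slope}.
\end{proof}

In the coordinates $(s,\psi)$, formula \eqref{dz} reads
\begin{equation}\label{dz2}
\zeta_s=e^{i\theta}\,\frac{q\psi_s^2-K\psi_\theta^2}{\psi_\theta},\qquad
\zeta_\psi=e^{i\theta}(q\theta_s-iq_s).
\end{equation}

In the supersonic region set $D_\pm=\partial_s\pm a\partial_\theta$, $\alpha=-D_+\tau$ and $\beta=-D_-\tau$. Equation \eqref{H} can be written as
\[
D_\mp D_\pm\psi=-2\frac{q_s}q\psi_s-\frac{q_\psi}qD_+\psi\,D_-\psi\pm(D_\pm a)\psi_\theta .
\]
In the coordinates $(s,\tau)$ we have $D_+=\partial_s-\alpha\partial_\tau$ and $D_-=\partial_s-\beta\partial_\tau$, and we obtain
\begin{equation}\label{ab}
\begin{aligned}
D_-\alpha&=\Big(1+\frac{q_\tau}q\Big)\alpha\beta-\frac{q_s}q(\alpha+\beta)-\frac{\beta-\alpha}{2a}D_+a,\\
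D_+\beta&=\Big(1+\frac{q_\tau}q\Big)\alpha\beta-\frac{q_s}q(\alpha+\beta)+\frac{\beta-\alpha}{2a}D_-a .
\end{aligned}
\end{equation}
Conversely, let $0<\alpha<\beta$ solve \eqref{ab}. Since $[D_+,D_-]=(D_-\alpha-D_+\beta)\partial_\tau$, the difference of the two equations is the integrability condition for $D_\pm\theta=\pm a$, that is, for
\begin{equation}\label{th}
\theta_\tau=\frac{2a}{\beta-\alpha},\qquad \theta_s=a\,\frac{\beta+\alpha}{\beta-\alpha}.
\end{equation}
Solving for $\tau$ gives a function $\psi(s,\theta)$ that satisfies the hypotheses of Lemma \ref{hod}, with $q\psi_s^2-K\psi_\theta^2=q\alpha\beta\psi^2$.

\section{Linearization}\label{s3}

Choose the units of velocity and pressure so that $q=K_s=1$ at $U_2$; then $\rho_2^3=\gamma+1$. Extend $U^1$ as a smooth function to a neighbourhood of $O$. By \eqref{G1}, the polar of $U^1(\zeta)$ can be parametrized near $U_2$ by $\sigma=\theta-\theta_2$. We write $s_R(\sigma,\zeta)$ and $\Sigma_R(\sigma,\zeta)$ for the downstream values of $s$ and $\Sigma$. Then $\partial_\sigma s_R<0$, and on the polar of $U_1$,
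\[
K=-\kappa_0\sigma+O(\sigma^2),\qquad \kappa_0=\kappa/\rho_2^2 .
\]
We seek a solution of \eqref{H} satisfying $s=s_R$, $\Sigma=\Sigma_R$ and \eqref{slope} on the boundary.

\medskip
\noindent{\bf Scaling.}
We first solve a periodic problem and later let the period tend to infinity. For $n>4N$ let $\T=\R/4n\mathbb Z$. Choose a smooth function $\ft$ on $\T$ that equals $|t|$ for $2N\le|t|\le n$, is comparable to $N+|t|$ for $|t|\le2n$, does not depend on $n$ for $|t|\le n$, and satisfies $|\ft'|\le1$ and $|\ft^{(j)}|\le C_j\ft^{1-j}$. Set
\begin{equation}\label{eps}
\ve(t)=\frac{2|z_0|}{\kappa_0\ft(t)},\qquad \sigma(t)=\frac{|z_0|}{\kappa_0}\ve^2,\qquad\text{so that}\quad \dot\sigma=-\ft'\ve^3 .
\end{equation}
Define $\theta(t)$ on $\R$ by $\dot\theta=\ve^3$, with $\theta=\theta_2+\sigma$ on $[-n,-2N]$. We impose the boundary conditions with the polar state of parameter $\sigma(t)$. They are the physical conditions on $[-n,-2N]$, and an auxiliary extension elsewhere.

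Fix $k=5$. The construction has four parameters, chosen in this order: $\delta$ small, $Z$ large, $r$ small, $N$ large. Constants $C$ are independent of all four, while $C_Z$ and $O(\cdot)$ may depend on $Z$. We write $o(1)$ for quantities tending to zero as $N\to\infty$. All estimates are uniform in $n$.

Let $\DD=(z_0,Z)\times\T$. The notation $L^pH^j$ refers to $L^p$ in $z$ and $H^j$ in $t$. Let $|g|_j$ be the $H^j$ norm of $g$ over $(t-1,t+1)$, the other variable being fixed. We call $g$ \emph{moderate} if $\sup|g|_k\le C_Z$, and \emph{negligible} if $\ve^{-3/4}g$ is moderate. Products and smooth functions of moderate functions are moderate. Since $\|\ve^{3/4}\|_{L^2(\T)}\le CN^{-1/4}$, a negligible function is $o(1)$ in $L^\infty H^k$. We use the standard inequalities \cite[Chapter 13]{Tay}
\begin{equation}\label{moser}
\begin{aligned}
|fg|_k&\le C(\|f\|_\infty|g|_k+\|g\|_\infty|f|_k),\\
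|[\partial_t^j,f]g|_0&\le C(\|f_t\|_\infty|g|_{k-1}+\|g\|_\infty|f_t|_{k-1}),\qquad j\le k .
\end{aligned}
\end{equation}
They may be integrated against any weight whose logarithm has a bounded $t$-derivative.

Suppose that an approximate shock position $\hat\zeta(t)$ is given, with
\begin{equation}\label{zh}
\|\ve^{-4}\hat\zeta\|_{H^{k+3/2}}=o(1).
\end{equation}
Using a fixed linear extension operator, choose $h(z,t)$, supported in $z<z_0+1$, with $\ve^2h(z_0,t)=s_R(\sigma,\hat\zeta)-s_R(\sigma,0)$ and $\|\ve^{-2}h\|_{H^{k+2}(\DD)}=o(1)$. Introduce coordinates $(z,t)$ by
\begin{equation}\label{coord}
\theta=\theta(t),\qquad s=s_R(\sigma,0)+\ve^2(z-z_0+h).
\end{equation}
The shock becomes the line $z=z_0$, and
\[
\partial_s=\frac{\partial_z}{\ve^2(1+h_z)},\qquad \partial_\theta=\ve^{-3}D,\qquad D=\partial_t-d\,\partial_z,\qquad d=\frac{s_t}{s_z},
\]
where $d/\ve$ is moderate. Condition \eqref{slope} becomes
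\[
q_s\psi_t=\ve\tan\omega\Big(\frac{q\psi_z}{1+h_z}+(1+h_z)\,d\,\frac K{\ve^2}D\psi\Big).
\]
Solving for $\psi_t$, we write it as
\begin{equation}\label{bc}
\psi_t=\tilde e\,\psi_z\qquad\text{on } z=z_0 .
\end{equation}
Let $e(t)$ be the value of $\tilde e$ for $\hat\zeta=0$. Then $e$ is positive and comparable to $\ve$, its derivatives are $O(\ve^2)$, and $\|\tilde e/e-1\|_{H^{k+1/2}}=o(1)$.

\medskip
\noindent{\bf The unknown.}
Let $A=\operatorname{Ai}(z)$ and $\xi=-A'/A$. Thus $A''=zA$ and $\xi'=\xi^2-z$, and $\xi=\sqrt z+\frac1{4z}+O(z^{-5/2})$ as $z\to\infty$. We write
\begin{equation}\label{ans}
\psi=\exp(t+\Lambda(t))\,\vf,\qquad \vf=A+w,\qquad \dot\Lambda=\lambda:=\frac{w(Z,t)}{A(Z)},
\end{equation}
where $w$ is periodic and $\Lambda$ is normalized by $\psi(z_0,-2N)=N^{-10}$. The modulation $\Lambda$ need not be small. Define
\[
V=w_t+\lambda A,\qquad \nu=\frac VA\Big|_{z=Z}=\dot\lambda+\lambda,\qquad
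\NN w=\frac{w_z+\xi w}{A}\Big|_{z=Z}+\sqrt Z\,\nu ,
\]
and let $X$ be the space with norm
\begin{align*}
\|w\|_X={}&\|(w,\nabla w)\|_{L^2H^k}+\|w_{zz}\|_{L^2H^{k-1}}\\
&+\|\nabla^2w\|_{L^2((z_0,z_0+1);H^k)}+\|(w,\nabla w)(Z,\cdot)\|_{H^k}.
\end{align*}
This norm controls $w$ in $L^\infty H^k$, $w_z$ in $L^\infty H^{k-1}$, $\lambda$ in $H^{k+1}$, and $w_z(z_0,\cdot)$ in $H^{k+1/2}$. Define $\chi(t)$ by $w(z_0,t)=e(t)\,(A'(z_0)+\chi(t))$. Let $\KK_1$ be the convex set of $w\in X$ such that
\begin{equation}\label{K1}
\begin{gathered}
\|\NN w\|_{H^k}\le r,\qquad \sqrt Z\,\|\nu\|_{H^k}\le 2C_0r,\\
\|w\|_X\le 2C_1r,\qquad \|\chi\|_{H^{k+3/2}}\le C_2r .
\end{gathered}
\end{equation}
The constants $C_0$ and $C_1$ come from Lemma \ref{lin}, and $C_2$ is chosen in Section \ref{s6}. Only $C_1$ and $C_2$ depend on $Z$. For large $N$ the set is nonempty, since $e=o(1)$ in every Sobolev norm.

\begin{lemma}\label{phi}
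Let $w\in\KK_1$. Then $\vf$ is comparable to $z-z_0+\ve$, and $\ve/\vf$ is moderate. The function $\tau_t-1$ is bounded by $C_Zr+o(1)$ in $L^\infty H^{k-1}\cap L^2H^k$, and so are its traces on $z=z_0$ and $z=Z$ in $H^k$.
\end{lemma}

\begin{proof}
The function $A_e=A+eA'(z_0)$ is comparable to $z-z_0+\ve$, and the $t$-derivatives of $\log A_e$ are $O(\ve)$. We have
\[
\frac\vf{A_e}-1=\frac{w-eA'(z_0)}{A_e}=\frac1{A_e}\Big(e\chi+\int_{z_0}^zw_z\Big).
\]
Use the first expression for $z\ge z_0+1$. For $z<z_0+1$ use the second, together with Hardy's inequality and the bound for $w_z$ in $L^\infty H^k\cap L^2H^{k+1}$ there. It follows that $\vf/A_e-1$ is bounded by $C_Zr+o(1)$ in $L^\infty H^k\cap L^2H^{k+1}$, and that its two traces are so bounded in $H^{k+1}$. Since $\tau_t=1+\lambda+\partial_t\log\vf$, the lemma follows.
\end{proof}

Each $w\in\KK_1$ determines $\hat\zeta$ and $\Sigma$ as follows. Solve the ordinary differential equation \eqref{pos} on $z=z_0$, $-n\le t\le-2N$, with $\zeta(-n)=0$ and with the coefficient evaluated at the polar state $(\sigma,\zeta)$. Let $\hat\zeta$ be this solution times a cutoff supported in $[-n,-2N]$ and equal to one on $[-n+1,-2N-1]$. Since $\tau_t\ge\frac12$, the local $H^{k+3/2}$ norms of $\hat\zeta$ are at most $C_ZN^{-10}\exp(N+t/2)$, which gives \eqref{zh}.

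Next define the footpoint $T(z,t)$ by $\tau(z_0,T)=\tau(z,t)$, and put
\[
\Sigma=\Sigma_R(\sigma(T),\hat\zeta(T)).
\]
This is a function of $\tau$ alone. By Lemma \ref{phi}, $|T-t|\le C_Z\log(1/\ve)$, so $\ve(T)/\ve(t)=1+o(1)$. Moreover, $T_t=\tau_t/\tau_t(z_0,T)$ is close to $1$ in $L^\infty H^{k-1}$. Hence composition with $T$ preserves moderate functions, and \eqref{eps} gives
\begin{equation}\label{Sig}
\begin{gathered}
\ve^{-2}\big(\Sigma-\Sigma_R(\sigma,0)\big)\ \text{ is negligible},\\
\sup\big|\ve^{-3}\Sigma_\tau+\ft'\,(\CA',0)\big|_k\le C_Zr+o(1).
\end{gathered}
\end{equation}
By the choice of $\sigma$ in \eqref{eps}, it follows that $\ve^{-2}K-z$ and $q-1$ are negligible.

\begin{lemma}\label{red}
For $w\in\KK_1$, equation \eqref{H} in $\DD$ is equivalent to
\begin{equation}\label{L}
\LL w:=w_{zz}+2g_1w_{zt}-g_2w_{tt}-zw-z(\partial_t+2)V=F,
\end{equation}
where $g_1,g_2$ and $F$ depend on $w$ and satisfy the following bounds: $g_1,g_2$ are negligible; $\partial_zg_1=o(1)$ in $\DD$; $\partial_zg_2=o(1)$ for $|z|\le1$; and $\|F\|_{L^2H^k}\le C_Zr^2+o(1)$. Condition \eqref{bc} is equivalent to
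\begin{equation}\label{chi}
\dot\chi+\chi=w_z-\Big(\lambda+\frac{\dot e}e\Big)(A'+\chi)+\Big(\frac{\tilde e}e-1\Big)(A'+w_z)\qquad\text{on } z=z_0 .
\end{equation}
On $z=Z$, up to errors bounded by $C_Zr^2+o(1)$ in $H^k$,
\begin{equation}\label{top}
\begin{gathered}
\tau_t=1+\nu,\qquad \ve^2\alpha=\xi-\sqrt Z-\NN w,\\
\ve^2\beta=\xi+\sqrt Z-\NN w+2\sqrt Z\,\nu .
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Write \eqref{H} in the coordinates \eqref{coord} and divide by the coefficient of $\psi_{zz}$. By \eqref{Sig}, the result is
\[
\psi_{zz}+2g_1\psi_{zt}-(z+g_2)\psi_{tt}=g_3\psi_z+g_4\psi_t+\frac{g_5(D\psi)^2+\ve g_6\psi_z^2}{\psi}.
\]
Here $g_1,g_2,g_5,g_6$ are negligible. So are $g_3,g_4$, apart from terms linear in $\nabla^2h$, which are $o(1)$ in $L^2H^k\cap L^\infty$. We have $\Sigma_z=\Sigma_\tau\vf_z/\vf=O(\ve^3/\vf)$. Thus $\partial_z(\ve^{-2}K)$ is bounded in $\DD$ and equals $1+o(1)$ for $|z|\le1$. As $g_1$ contains the factor $d$, the bounds on $\partial_zg_1$ and $\partial_zg_2$ follow.

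Substituting \eqref{ans} replaces $\partial_t$ by $\partial_t+1+\lambda$. This gives \eqref{L} with
\[
F=z\big(2\lambda w_t+(\dot\lambda+2\lambda)w+\lambda^2\vf\big)+F_1 .
\]
Each term of $F_1$ is one of the $g_i$ times a polynomial in $\vf$, $\nabla\vf$, $\lambda$, $\dot\lambda$, $\tau_t$, $\ve/\vf$ and $d/\ve$; for the term with $g_5$ we use $D\psi/\psi=\tau_t-d\vf_z/\vf$. By Lemma \ref{phi}, these factors are bounded, and their local norms $|\cdot|_k$ are bounded in $L^\infty+L^2(\DD)$. Hence \eqref{moser} gives $\|F_1\|_{L^2H^k}=o(1)$.

Equation \eqref{chi} is $\vf_t+(1+\lambda)\vf=\tilde e\vf_z$ divided by $e$. Finally, on $z=Z$ the function $a/\ve-\sqrt Z$ is negligible, and
\[
\tau_z=-\xi+\frac{\NN w-\sqrt Z\nu}{1+\lambda},\qquad \tau_t=1+\lambda+\frac{\dot\lambda}{1+\lambda}.
\]
Since $\ve^2\alpha=-\tau_z-(a/\ve)D\tau$ and $\ve^2\beta=-\tau_z+(a/\ve)D\tau$, we obtain \eqref{top}.
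\end{proof}

\section{A boundary value problem of mixed type}\label{s4}

With $g_1,g_2$ given, consider the linear problem
\begin{equation}\label{MB}
\LL w=F\ \text{ in }\DD,\qquad w(z_0,\cdot)=f_0,\qquad \NN w=f .
\end{equation}
It is elliptic near $z=z_0$ and hyperbolic near $z=Z$, where only the incoming wave is prescribed.

\begin{lemma}\label{lin}
There is an absolute constant $C_0$ such that, for each large $Z$, the following holds with a constant $C_1=C_1(Z)$. Suppose that
\[
\delta_g:=\sum_{i=1,2}\|g_i\|_{L^\infty H^k}+\|\partial_zg_1\|_\infty+\|\partial_zg_2\|_{L^\infty(|z|\le1)}
\]
is small enough, depending on $Z$. Then \eqref{MB} has a unique solution $w\in X$, and
\begin{align}
\|w\|_X&\le C_1\big(\|f\|_{H^k}+\|F\|_{L^2H^k}+\|f_0\|_{H^{k+3/2}}\big),\label{e1}\\
\sqrt Z\,\|\nu\|_{H^k}&\le C_0\|f\|_{H^k}+C_1\big(\|F\|_{L^2H^k}+\|f_0\|_{H^{k+3/2}}\big).\label{e2}
\end{align}
\end{lemma}

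\begin{proof}
Subtracting an $H^{k+2}$ extension of $f_0$ supported in $z<z_0+1$, we may assume that $f_0=0$. We first prove the estimates for solutions that are smooth in $t$. Unmarked norms are $L^2$ norms, and $\mathcal E$ denotes any quantity bounded by
\[
C_Z\big(\|F\|_{L^2H^k}^2+\|F\|_{L^2H^k}\|w\|_X+\delta_g\|w\|_X^2\big).
\]
For $1\le j\le k$, the function $v=\partial_t^{j-1}V$ satisfies
\begin{equation}\label{v}
\begin{gathered}
v_{zz}+2g_1v_{zt}-g_2v_{tt}-z(v_{tt}+2v_t+v)=F_j,\\
v|_{z=z_0}=0,\qquad (v_z+\xi v+\sqrt Zv_t)|_{z=Z}=A(Z)\,\partial_t^jf .
\end{gathered}
\end{equation}
Here $F_j$ consists of $\partial_t^jF$, commutators, and $2g_1A'\partial_t^j\lambda-g_2A\partial_t^{j+1}\lambda$. By \eqref{moser}, $\|F_j\|\le\|F\|_{L^2H^k}+C_Z\delta_g\|w\|_X$.

\smallskip
\noindent{\bf The multiplier $v+\frac12v_t$.}
For each $t$, the identity $\xi'=\xi^2-z$ gives
\[
E(v):=\int_{z_0}^Z(v_z^2+zv^2)\,\dd z+\xi(Z)v(Z)^2=\int_{z_0}^ZA^2\big|\partial_z(v/A)\big|^2\,\dd z .
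\]
The multiplier is chosen so that $\int_\T(v_{tt}+2v_t)(v+\frac12v_t)\,\dd t=0$, which removes the terms of indefinite sign. After one integration by parts, the terms containing $g_1$ and $g_2$ contribute $\mathcal E$. Thus \eqref{v} yields
\[
\int_\T E(v)\,\dd t+\frac{\sqrt Z}2\|v_t(Z)\|^2=A(Z)\int_\T\partial_t^jf\,\big(v+\tfrac12v_t\big)(Z,t)\,\dd t+\mathcal E .
\]
Move one derivative from $\partial_t^jf$ to $v$, and use $v(Z)=A(Z)\partial_t^{j-1}\nu$. We obtain
\begin{equation}\label{m1}
\frac1{A(Z)^2}\int_\T E(v)\,\dd t+\sqrt Z\,\|\partial_t^j\nu\|^2\le\frac C{\sqrt Z}\|f\|_{H^k}^2+\mathcal E .
\end{equation}

\smallskip
\noindent{\bf The $L^2$ norm of $\nu$.}
Let $I(z)=\int_{z_0}^zz'A(z')^2\,\dd z'$, so that $I(\infty)=-\int_{z_0}^\infty A'^2<0$. Multiply $\LL w=F$ by $A$ and integrate in $z$ only. With $W=V_t+2V$, we find
\[
A(Z)^2(f-\sqrt Z\nu)=\int_{z_0}^ZzAW\,\dd z+f_1
=I(Z)(\dot\nu+2\nu)-\int_{z_0}^ZI\,\partial_z(W/A)\,\dd z+f_1,
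\]
where $\|f_1\|^2=\mathcal E$. The asymptotics of $A$ give $\int_{z_0}^ZI^2A^{-2}\le CZ^{-1/2}A(Z)^{-2}$. Hence the last integral is at most $CZ^{-1/4}A(Z)^{-1}E(W)^{1/2}$. For large $Z$, the number $2I(Z)+\sqrt ZA(Z)^2$ stays away from zero. Applying \eqref{m1} with $j=1,2$ to bound $\|\nu\|$, and then with all $j$, we obtain
\begin{equation}\label{m2}
Z\|\nu\|_{H^k}^2\le C\|f\|_{H^k}^2+\mathcal E .
\end{equation}
By Hardy's inequality, $E(v)$ and $v(Z)$ control $v$ in $H^1(z_0,Z)$. Therefore $\|v\|^2+\|v_z\|^2+\|\nabla v(Z)\|^2\le C_Z\|f\|_{H^k}^2+\mathcal E$.

\smallskip
\noindent{\bf The derivative $v_t$.}
Let $b(z)$ be a cutoff supported in $|z|<1$ and equal to one near $z=0$. Choose $b_0>0$ so large that $\frac12(zb)'+2b_0z^2$ is strictly positive. Multiply \eqref{v} by $bv_z+b_0zv_t$ and integrate. This gives
\begin{multline*}
\iint\big(\tfrac12(zb)'+2b_0z^2\big)v_t^2
=b_0Z\int_\T (v_zv_t)(Z,t)\,\dd t\\
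-\iint\Big(\tfrac12b'v_z^2+(b_0+2zb)v_zv_t+zbvv_z\Big)+\mathcal E .
\end{multline*}
The derivative $\partial_zg_2$ occurs here only on the support of $b$. Hence $\|v_t\|^2\le C_Z\|f\|_{H^k}^2+\mathcal E$.

\smallskip
\noindent{\bf Recovery of $w$.}
The equation $\dot\lambda+\lambda=\nu$ bounds $\lambda$ in $H^{k+1}$. Then $w_t=V-\lambda A$ is bounded in $L^2H^k$, and $w_{zt}$ in $L^2H^{k-1}$. The equation bounds $w_{zz}-zw$ in $L^2H^{k-1}$. The Dirichlet problem for $\partial_z^2-z$ on $(z_0,Z)$ is invertible, because $A(z_0)=0$ and $A(Z)\ne0$. This bounds $w$, $w_z$ and $w_{zz}$ in $L^2H^{k-1}$. The condition $\NN w=f$ bounds $w_z(Z,\cdot)$. The operator is uniformly elliptic for $z\le z_0+2$, so the boundary $H^2$ estimate for $\partial_t^jw$, $j\le k$, bounds the remaining part of the norm. Thus $\|w\|_X^2\le C_Z\|f\|_{H^k}^2+\mathcal E$. For small $\delta_g$ this gives \eqref{e1}, and then \eqref{m2} gives \eqref{e2}.

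\smallskip
\noindent{\bf Existence and uniqueness.}
Project \eqref{MB} onto finitely many Fourier modes in $t$. The projection commutes with all our multipliers, so the estimates hold uniformly for the projected problem. That problem is a linear system of ordinary differential equations in $z$. Counting $\lambda$ as an unknown and its definition as a condition, it has as many conditions as free constants. It is injective by \eqref{e1}, hence solvable, and a weak limit solves \eqref{MB}. The same estimates with $k-1$ in place of $k$ apply to every solution in $X$ and give uniqueness.
\end{proof}

\section{The expansion fan}\label{s5}

Fix $w\in\KK_1$. Beyond $z=Z$ we solve \eqref{ab} in the variables $(s,\tau)$. We label each streamline by the value of $t$ at which it crosses $z=Z$. Thus $\Sigma$ and $\ve$ are functions of $t$, and $\dd\tau=\ell\,\dd t$ with $\ell=\tau_t(Z,t)$. Let $s_Z(t)$ be the value of $s$ on $z=Z$, and put
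\[
m=s-s_Z+\ve^2Z,\qquad z=m/\ve^2\ge Z .
\]
Since $q^2a=\sqrt{M^2-1}/\rho$ increases with $s$, the function $\alpha_0=\partial_s\log(q\sqrt a)$ is positive. We introduce unknowns $\ba,\bb$ by
\begin{equation}\label{norm}
\alpha=\alpha_0(1+\ba),\qquad \frac a\beta=\frac{\ve^3}2\bb,
\end{equation}
and write $\varpi=\alpha_0\ve^3/(2a)$ and $\Pi=\alpha/\beta=\varpi\bb(1+\ba)$. Divide the first equation in \eqref{ab} by $-\alpha_0\beta$, and use the second to compute $D_+(a/\beta)$. The result is
\begin{equation}\label{T}
\begin{aligned}
T_1\ba&:=\partial_\tau\ba-\varpi\bb\,\alpha_0^{-1}\partial_s\ba+\ba=G_1,\\
T_2\bb&:=\alpha_0^{-1}\partial_s\bb-(1+\ba)\partial_\tau\bb=G_2,
\end{aligned}
\end{equation}
where
\begin{align*}
G_1&=\Pi\Big(\alpha_0^{-1}\partial_s\log\frac{\alpha_0q}{\sqrt a}+(1+\ba)\frac{a_\tau}{2a}\Big)-(1+\ba)\,\partial_\tau\log(\alpha_0q\sqrt a),\\
G_2&=(\Pi-\ba)\bb+(1+\ba)\bb\,\partial_\tau\log\frac{\ve^3}q+(1-3\Pi)\frac{a_\tau}{\ve^3\alpha_0}.
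\end{align*}

The \emph{model system} is obtained by setting $q=1$, $a=\sqrt m$, $\alpha_0=1/(4m)$ and $\varpi=z^{-3/2}/8$, and dropping all $\tau$-derivatives. The Airy solution provides its exact solution
\[
\ba_*=4z(\xi-\sqrt z)-1,\qquad \bb_*=\frac{2\sqrt z}{\xi+\sqrt z}.
\]
The functions $\ba_*$ and $\bb_*-1$, and their images under powers of $z\partial_z$, are bounded by $Cz^{-3/2}$.

Let $s_3=p_2-p_3$. Fix $y_1>s_3$ so that \eqref{G2} still holds with $p_2-y_1$ in place of $p_3$. We flatten the boundary by
\[
s=y+s_Z(t)\exp(-y/\ve),\qquad 0\le y\le y_1 .
\]
Then $\partial_s=s_y^{-1}\partial_y$ and $\partial_\tau=\ell^{-1}(\partial_t-s_t\partial_s)$, with
\[
s_y=1+O(\ve),\qquad s_t=O\big(\ve^3\exp(-y/2\ve)\big).
\]
In particular $s_t=o(1)\,\ve^3/\sqrt m$, so the coefficient of $\partial_y$ in $T_1$ keeps its sign and size. In the rest of this section $\partial_t$ is taken at fixed $y$.

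We record the properties of the coefficients. They follow from \eqref{Sig} and from
\[
\frac Km=\frac1z\Big(\frac{K(s_Z,\Sigma)}{\ve^2}+(z-Z)\int_0^1K_s\big(s_Z+\vartheta(s-s_Z),\Sigma\big)\,\dd\vartheta\Big),
\]
in which $\ve^{-2}K(s_Z,\Sigma)-Z$ is negligible.
\begin{enumerate}
\item[(a)] The functions $a/\sqrt m$, $m\alpha_0$ and $z^{3/2}\varpi$ lie between $1/C$ and $C$. The $t$-derivatives of their logarithms, of $\log m$ and of $\log z$ are $O(\ve)$ in $|\cdot|_{k-1}$.
\item[(b)] These three functions, and the bounded function $\alpha_0^{-1}\partial_s\log(\alpha_0q/\sqrt a)$, differ from their model values by $z$ times a negligible function.
\item[(c)] The $\tau$-derivatives of $\log a$, $\log\alpha_0$ and $\log q$ have the form $\ve^3g/m$, with $|g|\le C$ and $|g_t|_{k-1}\le C_Zr+o(1)$. Note that $\ve^3/m\le Cz^{-3/2}$.
\end{enumerate}

Define
\[
\|g\|_{*,j}^2=\sum_{i\le j}\int_\T\int_0^{y_1}|\partial_t^ig|^2\Big(\frac Zz\Big)^3\frac{\dd y\,\dd t}m,\qquad \|g\|_*=\|g\|_{*,k}.
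\]
If $g$ is negligible, then $\|zg\|_*=o(1)$. Let $\KK_2$ be the convex set of pairs $(\ba,\bb)$ on $[0,y_1]\times\T$ such that
\begin{gather}
|\ba|+|\ba_t|\le C_3z^{-3/2},\quad |\bb-1|\le\tfrac12,\quad |\bb_t|\le\delta,\quad |\ba_y|+|\bb_y|\le\ve^{-3},\label{K2a}\\
\|\ba-\ba_*\|_*\le r/Z,\qquad \|\bb-\bb_*\|_*\le r .\label{K2b}
\end{gather}
It contains $(\ba_*,\bb_*)$. Given $(\ba,\bb)\in\KK_2$, freeze this pair in $T_i$ and $G_i$, and solve along characteristics
\begin{equation}\label{it}
\begin{aligned}
T_1\tilde\ba&=G_1,&\qquad \tilde\ba&=\ba_*&&\text{on } y=y_1,\\
T_2\tilde\bb&=G_2,&\qquad \tilde\bb&=2a/(\ve^3\beta[w])&&\text{on } y=0 .
\end{aligned}
\end{equation}
Here $\alpha[w]$ and $\beta[w]$ denote the values on $z=Z$ computed from \eqref{ans}.

\begin{lemma}\label{fan}
For a suitable $C_3$, independent of $Z$, we have $(\tilde\ba,\tilde\bb)\in\KK_2$ and
\begin{equation}\label{gain}
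\|(\tilde\ba-\ba_*)|_{y=0}\|_{H^k}\le CZ^{-3/4}r .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{K1} and \eqref{top},
\begin{equation}\label{dat}
\|\ell-1\|_{H^k}+\|(\tilde\bb-\bb_*)|_{y=0}\|_{H^k}\le CZ^{-1/2}r .
\end{equation}

\smallskip
\noindent{\bf Pointwise bounds.}
Once $C_3Z^{-3/2}\le\frac12$, we have $|G_1|+|\partial_tG_1|\le Cz^{-3/2}$ with $C$ independent of $C_3$. Also $T_1z^{-3/2}\ge\frac12z^{-3/2}$. Comparison along characteristics gives $|\tilde\ba|\le Cz^{-3/2}$. Differentiate the equation in $t$ and use it to eliminate $\tilde\ba_y$. Then $|T_1\tilde\ba_t|\le Cz^{-3/2}+C\delta|\tilde\ba_t|$, so $|\tilde\ba_t|\le Cz^{-3/2}$ for small $\delta$. This fixes $C_3$.

Parametrize a characteristic of $T_2$ by $\dd\varsigma=\alpha_0\,\dd s$. Along it $\dd\log z/\dd\varsigma\ge1/C$ and $|\dd t/\dd\varsigma|\le C$. Hence its length is $O(\log(1/\ve))$, and $\ve$ changes by a factor $1+o(1)$. Consequently
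\[
\int z^{-3/2}\dd\varsigma\le CZ^{-3/2},\qquad \int\ve\,\dd\varsigma=o(1),\qquad \int\sqrt m\,\dd\varsigma\le C .
\]
By \eqref{Sig} and \eqref{G2}, $\int\ve^{-3}|a_\tau|\,\dd s\le\frac14+C_Zr+o(1)$. Integrating $G_2$, we obtain
\[
|\tilde\bb-1|\le\tfrac14+CZ^{-3/2}+C_Zr+o(1)\le\tfrac12 .
\]
The field $\ell^{-1}\partial_t$ commutes with $\partial_y$. Applying it to the equation, we find that $g=\ell^{-1}\tilde\bb_t$ satisfies
\[
|T_2g|\le(Cz^{-3/2}+C_Z\ve)(1+|g|)+(C_Zr+o(1))\sqrt m .
\]
Gronwall's inequality and \eqref{dat} give $|\tilde\bb_t|\le CZ^{-3/2}+C_Zr+o(1)\le\delta$. The equations now show that $|\tilde\ba_y|+|\tilde\bb_y|\le C/m$. This proves \eqref{K2a}.

\smallskip
\noindent{\bf Weighted bounds.}
Put $\ba'=\tilde\ba-\ba_*$ and $\bb'=\tilde\bb-\bb_*$. After division by factors comparable to one, \eqref{it} becomes
\[
-z^{-3/2}m\,\ba'_y+c_1\ba'_t+c_2\ba'=R_1,\qquad m\,\bb'_y-c_3\bb'_t=R_2,
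\]
with $1/C\le c_i\le C$ and $|\partial_tc_i|\le C\delta$. The coefficient $c_3$ does not involve $\bb$. By \eqref{K2b} and \eqref{dat},
\[
\|\partial_tc_1\|_{*,k-1}+\|\partial_tc_2\|_{*,k-1}\le Cr,\qquad \|\partial_tc_3\|_{*,k-1}\le CZ^{-1/2}r .
\]
Up to the same factors, $R_1=G_1-T_1\ba_*$ and $R_2=G_2-T_2\bb_*$. These expressions are polynomials in $(\ba,\bb)$. By (b) and (c), their values at $(\ba_*,\bb_*)$ are $z$ times negligible functions. Apart from the term $-\ba\bb$ in $G_2$, each nonconstant monomial has a coefficient bounded in $|\cdot|_k$ by $Cz^{-3/2}+o(1)$. Hence \eqref{moser}, \eqref{K2a} and \eqref{K2b} give
\[
\|R_1\|_*\le CZ^{-3/2}r,\qquad \|R_2\|_*\le Cr/Z .
\]

Apply $\partial_t^j$, $j\le k$, to the two equations, multiply by $\partial_t^j\ba'$ and $\partial_t^j\bb'$ respectively, and integrate with the weight $(Z/z)^3/m$. For $\bb'$, the decrease of $(Z/z)^3$ in $y$ produces the term $(\frac32+o(1))\|\bb'\|_*^2$. For $\ba'$, the coefficient $c_2$ is coercive, the $y$-derivative of the weight costs only $CZ^{-3/2}\|\ba'\|_*^2$, and the boundary term at $y=0$ has the favourable sign. The commutators with $m$ and $z$ are $O(\ve)$ multiples of the $y$-derivative terms, which we eliminate by the equations. The other commutators are bounded by \eqref{moser}. Absorbing the terms with the factor $\delta$, we get
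\begin{align*}
\|\bb'\|_*&\le C\big(\|\bb'|_{y=0}\|_{H^k}+\|R_2\|_*+\|\partial_tc_3\|_{*,k-1}\big)\le CZ^{-1/2}r,\\
\|\ba'\|_*+Z^{-3/4}\|\ba'|_{y=0}\|_{H^k}&\le C\big(\|R_1\|_*+r\|(\ba',\ba'_t)\|_\infty\big)\le CZ^{-3/2}r .
\end{align*}
For large $Z$ these imply \eqref{K2b} and \eqref{gain}.
\end{proof}

\section{Solution to the Guderley configuration problem}\label{s6}

\noindent{\bf Existence of a fixed point.}
Given $(w,\ba,\bb)\in\KK_1\times\KK_2$, let $(\tilde\ba,\tilde\bb)$ solve \eqref{it}. Let $\tilde\chi$ be the periodic solution of \eqref{chi} with the right side computed from $w$. Then $\|\tilde\chi\|_{H^{k+3/2}}\le C_Z\|w\|_X+C_Zr^2+o(1)$, where the first constant does not depend on $C_2$. We choose $C_2$ so that this is at most $C_2r$. Finally, let $\tilde w$ solve \eqref{MB} with $g_1,g_2,F$ computed from $w$, and with
\[
f_0=e\,(A'(z_0)+\tilde\chi),\qquad f=\NN w+\ve^2\alpha[w]-\ve^2\alpha_0(1+\tilde\ba)|_{y=0}.
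\]
We have $\|f_0\|_{H^{k+3/2}}=o(1)$. Since $\xi-\sqrt Z=(1+\ba_*)/(4Z)$ on $y=0$, estimates \eqref{top} and \eqref{gain} give
\[
\|f\|_{H^k}\le CZ^{-7/4}r+C_Zr^2+o(1)\le r .
\]
By Lemmas \ref{red} and \ref{lin}, $\tilde w\in\KK_1$.

Thus $(w,\ba,\bb)\mapsto(\tilde w,\tilde\ba,\tilde\bb)$ maps $\KK_1\times\KK_2$ into itself. For fixed $n$ this set is convex and compact in the topology of uniform convergence. Along a convergent sequence, the coefficients and data of the linear problems converge uniformly, by interpolation. Every limit point of the images therefore solves the limiting linear problems, and these have unique solutions. So the map is continuous, and the Schauder theorem gives a fixed point.

At a fixed point, \eqref{H} and \eqref{bc} hold in $\DD$, and \eqref{ab} holds in the fan. The two values of $\beta$ on $z=Z$ agree by \eqref{it}, and those of $\alpha$ agree because $\NN w=f$.

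Now let $n\to\infty$. A subsequence converges locally to a solution for $t\in\R$ with the same bounds. For $t<-2N-1$ the boundary conditions are the physical ones, and $\hat\zeta$ solves \eqref{pos} with $\hat\zeta(-\infty)=0$. Since $\tau_t(z_0,\cdot)-1\in H^k(\R)$ and $T-t=O(\log|t|)$, we have
\begin{equation}\label{asy}
\tau\sim t,\qquad \ve\sim\frac{2|z_0|}{\kappa_0|\log\psi|}\qquad\text{as }\psi\to0 .
\end{equation}
From now on $\delta,Z,r,N$ are fixed, constants may depend on them, and $o(1)$ refers to the approach to $O$.

\begin{proposition}\label{core}
For small $\psi>0$, the solution just constructed defines a $C^2$ Euler flow in a region bounded by a shock $S^R$ with upstream state $U^1$ and by a curve $s=\bar s$, where $s_3<\bar s<y_1$. Both curves end at $O$. Along each streamline the pressure decreases strictly, and the flow passes from subsonic to supersonic. The limit \eqref{law} holds. Locally uniformly for $0<s\le\bar s$, as $\psi\to0$,
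\begin{equation}\label{lim}
\theta\to\theta_2+\int_0^sa\,\dd s',\qquad \Sigma\to\Sigma_2,\qquad \frac\zeta\psi,\ \zeta_\psi\to\frac{e^{i(\theta-\mu)}}{\rho c},
\end{equation}
where the right sides are evaluated in the Prandtl--Meyer expansion from $U_2$.
\end{proposition}

\begin{proof}
We check the inequalities of Lemma \ref{hod}. In the fan, $0<\alpha<\beta$ by \eqref{norm} and \eqref{K2a}. In the strip, $\psi_\theta$ has the sign of $\tau_t-d\tau_z$. In a fixed neighbourhood of $z=z_0$ we have $\tau_z>0$, and $d<0$ because $\partial_\sigma s_R<0$. Elsewhere $d\tau_z=O(\ve)$. Hence $\psi_\theta>0$. Moreover, $\ve^4\exp(-2t-2\Lambda)(q\psi_s^2-K\psi_\theta^2)$ is uniformly close to
\[
A'^2-zA^2=\int_z^\infty A^2>0 .
\]
The first derivatives of $\psi$ match across the noncharacteristic line $z=Z$. The equations and the regularity in $t$ then show that $\psi\in C^3$. Define $\zeta$ by \eqref{dz}, with $\zeta=\hat\zeta$ on $z=z_0$; this is consistent by \eqref{pos}. On that boundary the state and the slope are those of the polar of $U^1(\zeta)$, so its image is an admissible shock $S^R$.

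By \eqref{dz2}, $s$ increases along streamlines. Their length element is at most $C\psi\ve\vf^{-2}\dd z$ in the strip. In the fan it equals $2\psi qa\alpha(1-\Pi)^{-1}\dd s\le C\psi m^{-1/2}\dd s$. Both integrate to $O(\psi)$, so $\zeta=O(\psi)$. On $z=Z$ we have $\theta\to\theta_2$, and $\theta_s=a(1+O(z^{-3/2}))$ by \eqref{th}. Together with \eqref{dz2}, this proves \eqref{lim}.

By \eqref{G1}, $x_1$ increases along streamlines and decreases with $\psi$ along $S^R$. It increases with $\psi$ along $s=\bar s$ if $\bar s$ is close to $s_3$. Thus $(x_1,\psi)$ are global coordinates, and the sections $x_1=\mathrm{const}$ are intervals. On each section $x_2$ decreases strictly with $\psi$. Hence $\zeta$ is injective.

On $S^R$ we have $1-M^2\sim\kappa\sigma>0$, and $|\zeta|$ is comparable to $\psi$. By \eqref{eps} and \eqref{asy}, $\sigma\sim4|z_0|^3\kappa_0^{-3}(\log|\zeta|)^{-2}$. Since $\kappa_0^3=\kappa^3/(\gamma+1)^2$, we obtain \eqref{law}.
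\end{proof}

It remains to fill the sector between the fan and the flow $U^0$. There we use $(x_1,\psi)$ as coordinates and write $\partial_1$ for the derivative along streamlines. With $\lambda_\pm=\mp\rho c/\cos(\theta\pm\mu)$ and $\partial_\pm=\partial_1+\lambda_\pm\partial_\psi$, the Euler equations read $\partial_1\Sigma=0$ and $\partial_\pm\theta\pm a\,\partial_\pm p=0$. Put
\[
P=\partial_1\theta+a\,\partial_1p,\qquad Q=\partial_1\theta-a\,\partial_1p .
\]
The equations and their $\partial_1$-derivatives give
\begin{gather}
2\partial_-\theta=(1-\lambda_-/\lambda_+)P,\qquad 2\partial_+\theta=(1-\lambda_+/\lambda_-)Q,\label{PQ0}\\
\begin{aligned}
\partial_+P&=P\,\partial_1\log|\lambda_+|+\tfrac{P-Q}{2a}\,a_\Sigma\cdot\partial_+\Sigma,\\
\partial_-Q&=Q\,\partial_1\log\lambda_--\tfrac{P-Q}{2a}\,a_\Sigma\cdot\partial_-\Sigma .
\end{aligned}\label{PQ}
\end{gather}
Near $U_3$ the speed $\lambda_-$ increases with $p$ and decreases with $\theta$. Hence $\partial_1\log\lambda_-=-c_0Q+O(|P|)$, where $c_0$ is a positive function of the state.

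\begin{proposition}\label{stem}
The flow of Proposition \ref{core} has a $\partial_-$-characteristic $\CC$ from $O$, along which the state tends to $U_3$, beyond which it can be continued near $O$ as an entropy solution. The continuation contains a slip line $\Gamma$ and ends at a shock $S^M$ with upstream state $U^0$. It is continuous on each side of $\Gamma$, with limits $U_3$ and $U_4$ at $O$, and $|\nabla(p,\theta)|\le C/|\xx|$.
\end{proposition}

\begin{proof}
\noindent{\bf Approximate triple points.}
In the $(p,\theta)$-plane, the Prandtl--Meyer curve has slope $-a_3<0$ at $U_3$, and the polar of $U_0$ has slope $\theta_4'>0$ there. Let $\psi_j\downarrow0$. By \eqref{lim}, the streamline $\psi=\psi_j$ contains a point $O_j$, with $s(O_j)\to s_3$, at which $(p,\theta)$ lies on the polar of $U^0(O_j)$. Let $\CC_j$ be the forward $\partial_-$-characteristic from $O_j$. By \eqref{norm}, $\dd\theta/\dd\tau=\ve^3\bb/2$ along it. By \eqref{asy} this is integrable, so the state on $\CC_j$ is $U_3+o(1)$.

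Consider the problem with data on $\CC_j$ and with a slip line and a shock issuing from $O_j$. We use the classical local theory of hyperbolic free boundary problems in angular domains \cite{LY}. It gives a piecewise $C^1$ solution near the vertex under three conditions: the jump conditions hold at the vertex, they can be solved for the outgoing characteristic variables, and the product of the reflection coefficients has modulus less than one. Here that product is $JR$, so the theory applies. The solution can be continued as long as it stays near $U_3$ and $U_4$ and its piecewise $C^1$ norm stays bounded. We show that it exists for $x_1\le l$, with $l$ independent of $j$. Below, $o(1)$ tends to zero with $l$, uniformly in $j$.

Let $\Omega_3$ and $\Omega_4$ be the regions below and above the slip line. Put $x=x_1-x_1(O_j)$ and
\[
\fp(x)=\frac{c_*}{x_1|\log x_1|^3}.
\]
Then $\fp$ decreases, $x\fp$ increases, and $1/\fp$, $x_1\fp$ and $\int\fp\,\dd x$ are $o(1)$. By \eqref{asy}, \eqref{lim}, \eqref{PQ0} and $\frac12\le\bb\le\frac32$, we can choose $c_*$ so that
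\begin{equation}\label{onC}
(1-o(1))\,\fp\le P\le(3+o(1))\,\fp\qquad\text{on }\CC_j .
\end{equation}
Let $P_3,Q_3$ and $P_4,Q_4$ be the traces on the two sides of the slip line. Continuity of $\partial_1p$ and $\partial_1\theta$ across it gives
\begin{equation}\label{slip}
P_4=P_3-J'(P_3-Q_4),\qquad Q_3=Q_4-J'(P_3-Q_4),
\end{equation}
where $J'$ is the local value of $J$. Differentiating the polar relation along the shock gives
\begin{equation}\label{sh}
Q=(R'/L')P+O(1),
\end{equation}
where $R'$ and $L'$ are the local values of $R$ and $L$.

\smallskip
\noindent{\bf A priori estimates.}
Suppose that, up to some value of $x$,
\begin{equation}\label{boot}
\begin{gathered}
|P|\le20L\fp\ \text{ in }\Omega_3\cup\Omega_4,\qquad |P_4|\le8\fp,\\
|Q|\le20L\fp\ \text{ in }\Omega_4,\qquad Q\ge0\ \text{ in }\Omega_3 .
\end{gathered}
\end{equation}
By \eqref{onC}--\eqref{sh} and \eqref{G3}, these inequalities are strict at $x=0$. We show that they remain strict.

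Integrate along the shock, along streamlines in $\Omega_4$, and along $\partial_-$-characteristics in $\Omega_3$. This shows that the states are $U_3+o(1)$ and $U_4+o(1)$, and that $\Sigma(\psi)$ has total variation $o(1)$ in each region. By \eqref{Sig}, $|\partial_\pm\Sigma|\le C\fp$ at those points of $\Omega_3$ where $\psi-\psi_j$ is comparable to $x$.

Consider a $\partial_-$-characteristic in $\Omega_3$ leaving the slip line at $x=x_0$. Since the term $-c_0Q^2$ is negative, \eqref{PQ} and Gronwall's inequality give $Q\le C\fp(x_0)$ along it. For $x\le2x_0$ it follows that $Q=Q_3(x_0)+o(\fp)$. For $x\ge2x_0$ we have
\begin{equation}\label{ric}
-C(Q^2+\fp^2)\le\partial_-Q\le-Q^2/C+C\fp^2 .
\end{equation}
In particular $Q\le C/x$ in $\Omega_3$.

A $\partial_+$-characteristic reaching the slip line at $x$ leaves $\CC_j$ at $(\frac12+o(1))x$. Along it $\int Q\,\dd x=o(1)$, by \eqref{PQ0} and $Q\ge0$. On the half nearer to $\CC_j$ we have $|\partial_+\Sigma|\le C\fp$, and on the other half $Q\le C\fp$. Hence $\int(|P|+Q)|\partial_+\Sigma|\,\dd x=o(\fp)$, and $P$ changes by $o(\fp)$. The same holds on any initial piece of such a characteristic. By \eqref{onC},
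\[
0.9\,\fp\le P\le7\fp\qquad\text{in }\Omega_3 .
\]

In $\Omega_4$, \eqref{PQ} shows that $P$ and $Q$ change by $o(\fp)$ along their characteristics. Follow these backward from the slip line to the shock, and from the shock to the slip line. By \eqref{sh},
\[
Q_4(x)=\frac RL\,P_4(x')+o(\fp),\qquad x'=\frac{(1+o(1))x}L .
\]
Since $\fp(x)\le\fp(x')\le(L+o(1))\fp(x)$, we get $|Q_4|\le9\fp$, and likewise $|P|,|Q|\le9L\fp$ in $\Omega_4$. Now \eqref{slip} and \eqref{G3} give, in turn,
\[
0.7\,\fp\le P_4\le7.2\,\fp,\qquad Q_4\ge0.6\frac RL\fp,\qquad Q_3\ge0.4\frac RL\fp .
\]
Thus the wave leaving the slip line is an expansion. We have $\fp'=-(1+o(1))\fp/x_1$ and $x_1\fp=o(1)$. Therefore $0.3(R/L)\fp$ is a strict subsolution for the first inequality in \eqref{ric}, and $Q\ge0.3(R/L)\fp$ in $\Omega_3$. All the inequalities \eqref{boot} are strict, so the solution exists for $x_1\le l$ and satisfies $|P|+|Q|\le C/x$.

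\smallskip
\noindent{\bf Passage to the limit.}
Away from $O$, the functions $p$ and $\theta$ are uniformly Lipschitz, $\Sigma$ is equicontinuous on each side of the slip line, and the boundary curves have equicontinuous slopes. A subsequence therefore converges as $j\to\infty$. The limit is a weak solution across the limit $\CC$ of the curves $\CC_j$, and it has the stated properties.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm}.}
Take the incoming flow ahead of $S^R\cup S^M$, the flow of Proposition \ref{core} between $S^R$ and $\CC$, and that of Proposition \ref{stem} between $\CC$ and $S^M$. The states along each of these curves converge at $O$. So the curves are $C^1$ up to $O$ with the flat tangents, and the regions fit together around $O$. The resulting function is a bounded entropy solution in a punctured neighbourhood of $O$. A cutoff argument shows that it is one in the full neighbourhood. This gives (i).

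On each streamline through $S^R$, the Mach number increases with $s$ and equals one at exactly one point. These points form a $C^1$ curve, which ends at $O$ because $\zeta=O(\psi)$. This gives (ii). Part (iii) follows from \eqref{lim}, the monotonicity of $s$ along streamlines, and Proposition \ref{stem}. Part (iv) is contained in Proposition \ref{core}. $\square$

\medskip
\noindent{\bf Proof of Corollary \ref{cor}.}
Consider a shock across which $M^2-1$ falls from $\eta$ to $\eta y$, where $0\le y\le1$. By the oblique shock relations, it turns the flow by $\eta^{3/2}\Theta(y,\eta)/(\gamma+1)$ and increases $\log\CA$ by $\eta^3H(y,\eta)$. The functions $\Theta$ and $H$ are smooth up to $\eta=0$ and vanish at $y=1$, and
\[
\Theta(y,0)=(1-y)\sqrt{(1+y)/2}.
\]
The Prandtl--Meyer angle of the downstream state is $(\eta y)^{3/2}(\frac23+O(\eta))/(\gamma+1)$.

Let $\eta=M_0^2-1$, $M_1^2-1=\eta\varkappa$ with $0<\varkappa<1$, and $M_i^2-1=\eta y_i$ for $i=3,4$. The condition $\theta_3=\theta_4$ reads
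\begin{equation}\label{gap}
\Theta(0,\eta)-\Theta(y_4,\eta)+\big(\tfrac23+O(\eta)\big)y_3^{3/2}=g,
\end{equation}
where $g=\Theta(0,\eta)-\Theta(\varkappa,\eta)-\varkappa^{3/2}\Theta(0,\eta\varkappa)$. This function vanishes at $\varkappa=0$ and $\varkappa=1$. As $\eta\to0$ it converges in $C^1[0,1]$ to
\[
\frac{1-\varkappa}{\sqrt2}\Big(1+\frac\varkappa{1+\sqrt\varkappa}-\sqrt{1+\varkappa}\Big),
\]
which is positive on $(0,1)$, is less than $0.18$, and has simple zeros at both ends. Hence $g$ is comparable to $\varkappa(1-\varkappa)$, uniformly for small $\eta$.

The function $H(\varkappa,\eta)+\varkappa^3H(0,\eta\varkappa)-H(0,\eta)$ also vanishes at $\varkappa=0$ and $\varkappa=1$. So $\log(\CA_3/\CA_4)=O(\eta^3)(g+y_4)$. Since all the states have the same $\BB$, the condition $p_3=p_4$ determines $y_3$ continuously from $y_4$, with
\[
y_3=y_4+O(\eta^2)(g+y_4).
\]
Insert the positive part of $y_3$ in \eqref{gap}. The left side is less than $g$ at $y_4=0$ and greater than $\frac14$ at $y_4=\frac12$. So there is a root $y_4\in(0,\frac12)$. It is comparable to $g$, and therefore $y_3=(1+O(\eta^2))y_4>0$. This gives a flat Guderley configuration.

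For this configuration $J=O(\eta^2)$, and, up to factors $1+O(\eta)$,
\[
\Big(\frac{\theta_4'}{a_4}\Big)^2=1+\frac{(1-y_4)^2}{8y_4(1+y_4)}\ge\frac{25}{24},\qquad
\frac{\tan^2\omega_4}{\tan^2\mu_4}=\frac{2y_4}{1+y_4}\le\frac23 .
\]
Since $\partial_y\Theta<0$, both $\theta_2'$ and $\theta_4'$ are positive. Thus $R$ is bounded below and $L$ is bounded above, uniformly in $\varkappa$. Also $\theta_2\to0$ and $\omega_2\to\pi/2$ as $\eta\to0$. This proves \eqref{G1} and \eqref{G3}. Finally, $\CA'=O(\eta^{3/2})$ and the integral in \eqref{G2} is $O(\eta^{1/2})$, so \eqref{G2} holds for small $\eta$. $\square$

\end{document}
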